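\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newcommand{\sT}{{\mathsf T}}
\newcommand{\sL}{\mathsf L}
\newcommand{\sP}{\mathsf P}
\newcommand{\sS}{\mathsf S}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\op}{{\rm op}}
\newcommand{\toP}{\overset{P}{\to}}
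\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\SDP}{SDP}
\DeclareMathOperator{\Bin}{Bin}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\def\<{\langle}
\def\>{\rangle}

\title{Fundamental Limits of Semidefinite Programming\\
for Low-Rank Matrix Estimation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study semidefinite relaxations of least squares for a low-rank $n\times d$
matrix observed in Gaussian noise. Relaxations of $k$-means for a mixture of
Gaussians are a special case. Estimation is often possible below the spectral
threshold, but is conjectured to be computationally hard there.

We prove that, below this threshold, \emph{every} semidefinite relaxation of size
$\exp(o(n/\log^3 n))$ has the same asymptotic value as on pure noise, and that
all its near-optimal solutions are asymptotically orthogonal to the signal. The
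result holds for proportional and for diverging aspect ratios, and covers the
sum-of-squares hierarchy up to degree $n/\log^4n$. The threshold is sharp, and the
exponent in the size bound is optimal up to the logarithmic factor.

The proof rests on a general theorem. For Gaussian and product null models, a
lower bound against polynomials of degree $D$ that tolerates a small amount of
noise implies a lower bound against all semidefinite relaxations of size
$\exp(cD/\log^3D)$. As further consequences we obtain nearly exponential lower
bounds for the Sherrington--Kirkpatrick model and for Max-3XOR.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

Semidefinite programming (SDP) is one of the most powerful general methods for
estimating structured low-rank matrices. Its standard benchmark is the
\emph{spiked model}, in which the data are
\begin{equation}\label{eq:model}
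 A=s_n\Lambda\Theta^\sT+Z\in\R^{n\times d},\qquad s_n=(nd)^{-1/4}.
\end{equation}
The factors $\Lambda\in\R^{n\times r}$ and $\Theta\in\R^{d\times r}$ have i.i.d.\
rows with laws $\mu_\Lambda$ and $\mu_\Theta$, the entries of $Z$ are i.i.d.\
standard Gaussian, and the three matrices are independent. The rank $r$ is fixed,
while $n,d\to\infty$ with $d/n\to\delta\in(0,\infty]$.

Write $\sP_\lambda$ for the orthogonal projector onto the column span of a matrix
$\lambda$. Minimizing $\|A-\lambda\theta^\sT\|^2$ over all $\theta$, and over
$\lambda$ in a set $\cX$ that encodes the structure of $\Lambda$, leads to
\begin{equation}\label{eq:LS}
 \max_{\lambda\in\cX}\ \<Y,\sP_\lambda\>,\qquad
 Y:=\frac{AA^\sT-dI_n}{\sqrt{nd}} .
\end{equation}
A relaxation replaces $\{\sP_\lambda:\lambda\in\cX\}$ by a tractable convex set
$\cC$ that contains it and does not depend on the data. We say that $\cC$ has
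\emph{size $R$} if it is an affine image of the intersection of the cone of
$R\times R$ positive semidefinite matrices with an affine subspace, and we set
\[
 \SDP_\cC(y):=\sup_{X\in\cC}\<y,X\> .
\]

\begin{example}[Clustering]
If the rows of $\lambda$ are standard basis vectors of $\R^k$, then \eqref{eq:LS}
is the $k$-means problem. The Peng--Wei relaxation \cite{PW} has size $O(n^2)$.
The convex hull of all the $\sP_\lambda$ is exact and has size at most $k^n$.
\end{example}

\begin{example}[Sum of squares]\label{ex:sos}
For $\cX=\{\pm1\}^n$, the sum-of-squares (SoS) relaxation of degree $2\ell$ has
size at most $(en/\ell)^\ell$.
\end{example}

The information-theoretic limits of model \eqref{eq:model} were determined by
Miolane \cite{Mio} for $\delta<\infty$, and by Montanari and Wu \cite{MW} for
$\delta=\infty$. They can lie far below the \emph{spectral threshold}, at which
the top eigenvectors of $Y$ become informative. With $k$ clusters and signal
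strength $q_\Theta$ normalized as in \cite{MW}, weak recovery is possible from
$q_\Theta\approx2\sqrt{k\log k}$ for large $k$, whereas spectral methods need
$q_\Theta>k$. The latter value is conjectured to be the threshold for efficient
algorithms \cite{LDBKMZ,MW}. We ask whether any semidefinite relaxation, however
it is designed, can enter this gap. Our results are as follows.

\begin{description}
\item[Low-degree hardness implies semidefinite hardness.]
Suppose that polynomials of degree $D$ cannot separate a planted distribution
from a Gaussian or product null. Then, after an arbitrarily small damping of the
objective, no relaxation of size $\exp(cD/\log^3D)$ has a substantially larger
value on planted instances than on null ones (Theorem~\ref{thm:transfer}). An
implication of this kind was conjectured for SoS by Hopkins, Kothari, Potechin,
Raghavendra, Schramm and Steurer \cite{HKPRSS}. We need no symmetry of the planted
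distribution and no structure in the relaxation.

\item[Low-rank matrix estimation.]
At and below the spectral threshold, every relaxation of \eqref{eq:LS} of size
$\exp(o(n/\log^3n))$ fails to estimate $\Lambda$ (Theorem~\ref{thm:main}). For
clustering, $q_\Theta=k$ is therefore the exact threshold of this class of methods
(Corollary~\ref{cor:gmm}).

\item[Other problems.]
No relaxation of that size improves on the spectral bound for the
Sherrington--Kirkpatrick (SK) model (Corollary~\ref{cor:sk}), or on a random
assignment for Max-3XOR (Corollary~\ref{cor:xor}). The strongest earlier bounds
that we know of are SoS degree $n^c$, for a small $c>0$, in the first case
\cite{GJJPR}, and quasi-polynomial size in the second \cite{LRS}.
\end{description}

These bounds are unconditional, but they do not cover all efficient algorithms.
The data must enter through the objective, and our statements concern the solution
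of the relaxation rather than an arbitrary post-processing of it.

Section~\ref{sec:related} discusses earlier work, and Section~\ref{sec:general}
states the general theorems. They are applied to model \eqref{eq:model} in
Section~\ref{sec:lowrank}, to clustering in Section~\ref{sec:gmm}, and to
constraint satisfaction in Section~\ref{sec:csp}. The proofs are in the
appendices.

\subsection{Notations and conventions}

We write $S_R^+$ for the cone of $R\times R$ positive semidefinite matrices,
$\|\cdot\|$ for the Euclidean, Frobenius or Hilbert--Schmidt norm, and
$\|\cdot\|_\op$ for the operator norm. For a function $f$ on a probability space
$(\Omega,\QQ)$ we let $\|f\|_p=(\E_\QQ\|f\|^p)^{1/p}$. The letters $c,C$ denote
positive constants that may change from line to line.

\section{Further related work}\label{sec:related}

Much of the evidence for computational gaps in low-rank estimation comes from
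low-degree polynomials. Even, Giraud and Verzelen \cite{EGV} use them for
clustering. Li \cite{Li} and Fu, Jones, Sohn and Wein \cite{FJSW} recently showed
that polynomials of growing degree, up to $o(n)$ in \cite{FJSW}, do not improve on
approximate message passing in the rank-one Wigner model. Bandeira, Kunisky and
Wein \cite{BKW} gave low-degree evidence that the spectral bound for constrained
PCA cannot be improved, using a negatively spiked Wishart model. This was extended
to higher rank in \cite{BBKMW}. We use their planted distribution.

Lower bounds for SDPs have required a separate analysis of each relaxation. For
the SK model, the basic SDP was treated in \cite{MS} and SoS of degree $n^c$ in
\cite{GJJPR}. For sparse and tensor PCA, see \cite{HKPRSS,PR}. The high-degree
results use pseudo-calibration \cite{BHKKMP}, which builds a candidate moment
matrix from a low-degree likelihood ratio. Proving that this matrix is positive
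has required long, problem-specific arguments. The closest general result is that
of \cite{HKPRSS}, which uses robustness to noise to reduce SoS to the eigenvalues
of low-degree \emph{matrix} polynomials, and conjectures that scalar polynomials
suffice (see also \cite{RSS}). The framework of \cite{HKPRSS} differs from ours,
notably in allowing constraints that depend on the instance, so we do not claim
that conjecture verbatim.

Lee, Raghavendra and Steurer \cite{LRS} proved the first superpolynomial lower
bounds for arbitrary SDPs on explicit problems: $\exp(\Omega(n^{2/13}))$ for the
cut polytope, and quasi-polynomial for approximating constraint satisfaction
problems. For linear programs, bounds of the form $\exp(n^c)$ are known for
worst-case \cite{KMR} and random \cite{BR} instances. We take from \cite{LRS} the
idea of replacing a positive matrix-valued function by a low-degree square. Their
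approximation is made against one bounded test function, with a degree polynomial
in the inverse error. The tests that arise from pseudo-calibration can be
exponentially large, so we need exponentially small error. Obtaining it is our
main technical contribution.

\section{From low-degree polynomials to semidefinite programs}\label{sec:general}

\subsection{Background: degree and noise}

The null model $(\Omega,\QQ)$ is one of the following.
\begin{itemize}
\item[(G)] $\Omega=\R^N$ with the standard Gaussian measure. Degree means total
degree, and $T_tf(z)=\E f(e^{-t}z+\sqrt{1-e^{-2t}}\,z')$ with $z'\sim\QQ$.
\item[(P)] A product of $N$ finite probability spaces with full support. A
polynomial of degree at most $D$ is a sum of functions of at most $D$ coordinates.
The operator $T_t$ resamples each coordinate independently with probability
$1-e^{-t}$.
\end{itemize}
In both cases every $f\in L^2$ has an orthogonal expansion $f=\sum_{k\ge0}f_k$ by
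degree, and $T_t=e^{-t\sL}$, where $\sL f_k=kf_k$. For a probability measure $\PP$
on $\Omega$ with finite moments, the low-degree advantage is
\[
 \chi_D(\PP):=\sup\big\{\E_\PP f:\ \deg f\le D,\ \E_\QQ f=0,\ \E_\QQ f^2\le1\big\}.
\]
Thus $1+\chi_D^2$ is the usual squared norm of the low-degree likelihood ratio,
and a low-degree lower bound states that $\chi_D=O(1)$ or $\chi_D=o(1)$.

\subsection{Approximation by positive polynomials}

It is elementary that $T_\eps F$ is exponentially close to a polynomial of degree
$D$. Our first theorem shows that, if $F$ is positive semidefinite, the polynomial
can be taken positive semidefinite \emph{everywhere}, at almost no cost.

\begin{theorem}\label{thm:approx}
For every $\eps\in(0,1]$ there are $c,C>0$, depending only on $\eps$, such that
the following holds in settings {\rm(G)} and {\rm(P)}. For all $D\ge2$ and all
$F:\Omega\to S_R^+$ with $\|F\|_8<\infty$, there is a polynomial
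$\widehat F:\Omega\to S_R^+$ of degree at most $D$ with
\[
 \|T_\eps F-\widehat F\|_4\le CR\,e^{-cD/\log^3D}\,\|F\|_8 .
\]
\end{theorem}

The proof is in Appendix~\ref{app:approx}, and starts from a simple identity. If
$0\preceq F\preceq I$ and $G=T_tF$, then
\begin{equation}\label{eq:logistic}
 G=G^2+G(I-G),\qquad 0\preceq G(I-G)\preceq I/4 .
\end{equation}
The first term is the square of a smoothed function. The second has the same form
as $F$ and is four times smaller, so the step can be repeated. Smoothing between
steps keeps the degree from doubling. To reach a nearly linear exponent we add a
second mechanism, which uses further noise to split the high-degree part off a
square, with no cross terms, and returns it to the remainder.

\begin{remark}[Pseudo-calibration]
Let $(x,z)$ have any joint law with finite moments, and let $M(x)\in S_R^+$ be
bounded. The pseudo-calibrated matrix is the polynomial $\Psi$ of degree at most
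$D$ with $\E_\QQ\<\Psi,f\>=\E\<M(x),f(z)\>$ for all matrix polynomials $f$ of
degree at most $D$. Apply Theorem~\ref{thm:approx} to the projector $F$ onto the
negative eigenspace of $T_\eps\Psi$. Since $\E_\QQ\<\Psi,\widehat F\>\ge0$, we get
\[
 \E_\QQ\Tr(T_\eps\Psi)_-\le CR^{3/2}e^{-cD/\log^3D}\|\Psi\|_2 .
\]
After adding noise, the pseudo-calibrated matrix is therefore always positive up
to a nearly exponentially small relative error.
\end{remark}

\subsection{Comparison of planted and null values}

\begin{theorem}\label{thm:transfer}
For every $\eps\in(0,1]$ there are $c,C>0$, depending only on $\eps$, such that
the following holds in settings {\rm(G)} and {\rm(P)}. Let $\cC\subset\R^p$ be a
nonempty bounded set of size $R$, let $y:\Omega\to\R^p$ be a polynomial of degree
at most $D$, where $D\ge2$, and put $v(z)=\SDP_\cC(y(z))$. Then for every $\PP$,
writing $\chi=\chi_{2D}(\PP)$,
\begin{equation}\label{eq:transfer}
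 \E_\PP\SDP_\cC(T_\eps y)\le\E_\QQ v+\chi\sqrt{\Var_\QQ(v)}
 +C(1+\chi)R^2e^{-cD/\log^3D}\diam(\cC)\,\|y\|_8 .
\end{equation}
\end{theorem}

We prove this in Appendix~\ref{app:transfer}. In applications, the left side is
large because $\cC$ contains the planted solution, and the last two terms are
negligible. The relaxation must then have a large value on null instances, even
though these have no good solution.

\section{Low-rank matrix estimation}\label{sec:lowrank}

Every projector of rank $r$ belongs to
\[
 \cF_{n,r}:=\{X\in\R^{n\times n}:\ 0\preceq X\preceq I,\ \Tr X=r\},
\]
and maximizing $\<Y,X\>$ over this set is PCA. Intersecting a relaxation with
$\cF_{n,r}$ tightens it and adds at most $2n$ to its size. We therefore consider
subsets of $\cF_{n,r}$.

\begin{assumption}\label{ass}
The law $\mu_\Lambda$ is sub-Gaussian with mean zero and covariance $I_r$. The sets
$\cC=\cC_n\subseteq\cF_{n,r}$ are deterministic, have size $R_n$ with
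$\log R_n=o(n/\log^3n)$, and satisfy $\dist(\sP_\Lambda,\cC_n)\toP0$ in Frobenius
norm.
\end{assumption}

The last condition only asks that the signal be approximately feasible. It forces
$\cC$ to contain many spurious points.

\begin{proposition}\label{prop:subspace}
Let Assumption~\ref{ass} hold, fix $\alpha\in(0,1)$, and let $\sP_E$ be the
projector onto a uniformly random subspace $E\subset\R^n$ of dimension
$\lceil\alpha n\rceil$. Then $\inf_{X\in\cC}\<I-\sP_E,X\>\toP0$.
\end{proposition}

Assume that $\mu_\Theta$ has a finite second moment, and let $q$ be the largest
eigenvalue of $\int\theta\theta^\sT\mu_\Theta({\rm d}\theta)$. The spectral
threshold is $q=1$. The right edge of the bulk spectrum of $Y$ is
$\lambda_+:=2+\delta^{-1/2}$.

\begin{theorem}\label{thm:main}
Consider model \eqref{eq:model} with $d/n\to\delta\in(0,\infty]$, under
Assumption~\ref{ass}. If $q\le1$, then:
\begin{enumerate}
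\item[$(a)$] $\SDP_\cC(Y)\toP r\lambda_+$. In particular, the limit is the same as
for pure noise.
\item[$(b)$] Every random $\widehat X\in\cC$ with
$\<Y,\widehat X\>\ge\SDP_\cC(Y)-o_P(1)$ satisfies
$\<\widehat X,\sP_\Lambda\>\toP0$.
\end{enumerate}
\end{theorem}

The condition $q\le1$ is sharp, since for $q>1$ PCA has a non-vanishing overlap
with $\Lambda$ \cite{BN,Fel}. No restriction is placed on the rate at which $d/n$
diverges.

The same argument applies to the SK model. Let $W$ be symmetric, with independent
centered Gaussian entries on and above the diagonal, of variance $2/n$ and $1/n$
respectively. Recall that $\max_{x\in\{\pm1\}^n}x^\sT Wx/n$ converges to
approximately $1.526$.

\begin{corollary}\label{cor:sk}
If $\cC$ contains $\{xx^\sT/n:x\in\{\pm1\}^n\}$ and has size
$\exp(o(n/\log^3n))$, then $\SDP_\cC(W)\ge2-o_P(1)$. This holds in particular for
SoS of degree at most $n/\log^4n$.
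\end{corollary}

The three results are proved in Appendix~\ref{app:lowrank}.

\section{Clustering under the Gaussian mixture model}\label{sec:gmm}

We use the model of \cite[Section 5.2]{MW}. The rows of $\Lambda$ are uniform on
the standard basis of $\R^k$, and the rows of $\Theta$ have mean zero and
covariance $q_\Theta I_k$. Thus the rows of $A$ are $n$ samples from a mixture of
$k\ge2$ Gaussians with nearly orthogonal centers. The quality of a solution $X$ is
measured by $\<X,\sP_\Lambda\>$. This equals $k$ for the true partition and
$1+o_P(1)$ for a random one.

\begin{corollary}\label{cor:gmm}
Let $d/n\to\delta\in(0,\infty]$. Suppose that
$\cC\subseteq\{X\in\cF_{n,k}:X\one=\one\}$ has size $\exp(o(n/\log^3n))$, and
contains the projector of every partition into $k$ classes whose sizes differ by
at most one. If $q_\Theta\le k$, then every random $\widehat X\in\cC$ with
$\<Y,\widehat X\>\ge\SDP_\cC(Y)-o_P(1)$ satisfies
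\[
 \<\widehat X,\sP_\Lambda\>\toP1 .
\]
\end{corollary}

The proof is in Appendix~\ref{app:examples}. By \cite{EGV}, exact $k$-means
achieves partial recovery once
$q_\Theta\ge C(\sqrt{k\log k}+\delta^{-1/2}\log k)$. For large $k$ there is
therefore an interval of signal strengths in which a program of size $k^n$
succeeds, while all those of size $\exp(o(n/\log^3n))$ fail. We do not know
whether the factor $\log^3n$ can be removed.

\section{Beyond Gaussian noise: constraint satisfaction}\label{sec:csp}

We illustrate setting (P) with random 3XOR. Let $N=\binom n3$ and $m=\Delta n$.
Independently for each triple $e\subset\{1,\dots,n\}$, let $z_e$ be a uniform sign
with probability $m/N$, and zero otherwise. For $x\in\{\pm1\}^n$, write
$x_e=\prod_{i\in e}x_i$. The objective $\sum_ez_ex_e/m$ is the normalized
difference between the numbers of satisfied and violated equations. Its maximum is
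$O_P(\Delta^{-1/2})$, by Hoeffding's inequality and a union bound.

\begin{corollary}\label{cor:xor}
Fix $a>0$ and let $1\le\Delta\le n^{1/2-a}$. If $\cC\subseteq[-1,1]^N$ contains all
the vectors $(x_e)_e$ and has size $\exp(o(n/(\Delta^2\log^3n)))$, then
$\SDP_\cC(z/m)\toP1$.
\end{corollary}

The proof is in Appendix~\ref{app:examples}. The bound matches the refutation
algorithms of \cite{RRS} up to logarithmic factors in the exponent. Taking $\Delta$
a large constant shows that no relaxation of size $\exp(o(n/\log^3n))$
approximates Max-3XOR within a constant factor larger than $1/2$.

\appendix

\section{Technical lemmas}\label{app:tech}

Functions on $\Omega$ may take values in any real separable Hilbert space $\cH$.
The operators $\sL$ and $T_t$ act on them coordinatewise, and we write
$B_{>K}=\sum_{k>K}B_k$.

\subsection{Keeping track of the noise}

Fix $t>0$ and let $\rho=e^{-t}$. We write $T_tf(z)=\E_\omega f(\Phi(z,\omega))$,
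where $\omega$ ranges over an auxiliary probability space $\Omega'$.
\begin{itemize}
\item In (G), $\omega$ is standard Gaussian in $\R^N$ and
$\Phi(z,\omega)=\rho z+\sqrt{1-\rho^2}\,\omega$.
\item In (P), each coordinate $\omega_e=(b_e,z'_e)$ consists of a Bernoulli$(\rho)$
variable and an independent copy of $z_e$. We set $\Phi_e=z_e$ if $b_e=1$, and
$\Phi_e=z'_e$ otherwise.
\end{itemize}
The space $\Omega'$ is again of type (G) or (P). Let $\sL'$ be its degree operator
and $\Pi_j$ the projection onto degree $j$ in $\omega$. For $B:\Omega\to\cH$,
define
\[
 V_tB:\Omega\to L^2(\Omega';\cH),\qquad (V_tB)(z)=B(\Phi(z,\cdot)).
\]
The operators $\sL'$ and $\Pi_j$ act only on the target space of $V_tB$. Unless
stated otherwise, degree refers to the variable $z$.

\begin{lemma}\label{lem:dilation}
The following hold for all $B\in L^2(\Omega;\cH)$.
\begin{enumerate}
\item[$(a)$] $V_t$ is an isometry on $L^2$ and a contraction on $L^8$, and it does
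not increase degree.
\item[$(b)$] $\|\Pi_jV_tB\|_2^2=\sum_k\Pr\{\Bin(k,1-\rho^2)=j\}\,\|B_k\|_2^2$.
\item[$(c)$] $2^{-\sL'}V_t=\widetilde V\kappa^{\sL}$, where $\kappa\in(0,1)$
depends only on $t$, and $\widetilde V$ is a contraction from $L^8(\Omega;\cH)$ to
$L^8(\Omega;L^2(\Omega';\cH))$ that does not increase degree.
\end{enumerate}
\end{lemma}

\begin{proof}
$(a)$ The point $\Phi(z,\omega)$ has law $\QQ$. Together with Jensen's inequality,
this gives the statements on norms. For fixed $\omega$, the map
$\Phi(\cdot,\omega)$ is affine in (G) and acts coordinatewise in (P), which gives
the statement on degree.

$(b)$ For $u\in(0,1)$, let $\tilde\omega$ be obtained from $\omega$ by the Markov
kernel $u^{\sL'}$, and put $u'=\rho^2+u(1-\rho^2)$. In (G), the points
$\Phi(z,\omega)$ and $\Phi(z,\tilde\omega)$ have correlation $u'$. In (P), their
$e$-th coordinates are the same variable with probability $u+(1-u)\rho^2=u'$, and
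are independent otherwise. In both cases
\[
 \sum_ju^j\|\Pi_jV_tB\|_2^2
 =\E\<B(\Phi(z,\omega)),B(\Phi(z,\tilde\omega))\>
 =\sum_k\big(\rho^2+u(1-\rho^2)\big)^k\|B_k\|_2^2 .
\]
Now compare the coefficients of $u^j$.

$(c)$ In (G), let $\sigma^2=1-\rho^2$ and $\kappa^2=\rho^2+\sigma^2/4$. With
$\omega'$ an independent standard Gaussian vector,
\[
 (2^{-\sL'}V_tB)(z,\omega)
 =\E_{\omega'}B\Big(\rho z+\frac\sigma2\omega+\sqrt{1-\kappa^2}\,\omega'\Big)
 =(\kappa^\sL B)\Big(\frac{\rho z+\sigma\omega/2}{\kappa}\Big).
\]
In (P), $2^{-\sL'}V_tB$ is the mean of $B$ at a point with independent
coordinates. The $e$-th coordinate is $\Phi_e(z,\omega)$, $z_e$, or a fresh sample,
with respective probabilities $1/2$, $\rho/2$ and $(1-\rho)/2$. Take
$\kappa=(1+\rho)/2$, and let $\widetilde V$ choose between the first two options
with probabilities $1/(1+\rho)$ and $\rho/(1+\rho)$. In both settings the
properties of $\widetilde V$ follow as in $(a)$.
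\end{proof}

\subsection{Polynomial approximation in $L^8$}

Truncation by degree behaves badly outside $L^2$. We replace it by the following
dual form of an estimate of Mendel and Naor \cite{MN}, proved by their method.

\begin{lemma}\label{lem:analytic}
For $\kappa\in(0,1)$ there is $\vartheta\in(0,1)$, depending only on $\kappa$, with
the following property. For every $B\in L^8(\Omega;\cH)$ and every integer
$K\ge0$, some polynomial $\widehat B$ of degree at most $K$ satisfies
$\|\kappa^\sL B-\widehat B\|_8\le\vartheta^{K}(1-\vartheta)^{-1}\|B\|_8$.
\end{lemma}

\begin{proof}
By Stein's interpolation argument \cite[Chapter III, Theorem 1]{Stein}, a symmetric
Markov semigroup $e^{-\tau\sL}$ is a contraction on $L^p$ for complex $\tau$ with
$|\arg\tau|<\frac\pi2(1-|2/p-1|)$. For $p=8$ the angle is $\pi/8$. By the
Marcinkiewicz--Zygmund theorem, the same holds for functions with values in the
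complexification of $\cH$. Hence $\|\zeta^\sL B\|_8\le\|B\|_8$ for all $\zeta$ in
\[
 U=\{0\}\cup\{e^{-\tau}:|\arg\tau|<\pi/8\}.
\]
This is an open subset of the unit disc, star-shaped about $0$, that contains
$[0,1)$. The map $\zeta\mapsto\zeta^\sL B=\sum_k\zeta^kB_k$ is holomorphic into
$L^2$ and bounded in $L^8$ on $U$, so it is holomorphic into $L^8$.

Let $\psi$ map the unit disc conformally onto $U$, with $\psi(0)=0$, and expand
$\psi(w)^\sL B=\sum_kw^kC_k$. Each $C_k$ is a linear combination of
$B_0,\dots,B_k$, and $\|C_k\|_8\le\|B\|_8$ by Cauchy's estimate. With
$w=\psi^{-1}(\kappa)$, take $\vartheta=|w|$ and
$\widehat B={\rm Re}\sum_{k\le K}w^kC_k$.
\end{proof}

\subsection{Factorization of a relaxation}

The next lemma combines the factorization theorem \cite{GPT} with a rescaling in
the spirit of \cite{BDP}.

\begin{lemma}\label{lem:factor}
Let $\cC\subset\R^p$ be bounded and of size $R$, and let $X_1,\dots,X_\ell\in\cC$.
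There are $R'\le R$, matrices $M_i\in S_{R'}^+$, convex weights $(\beta_i)$ and a
Borel map $F:\R^p\to S_{R'}^+$ such that, for all $y$ and $i$,
\[
 \SDP_\cC(y)-\<y,X_i\>=\<F(y),M_i\>,\qquad
 \sum_j\beta_jM_j=I,\qquad \Tr M_i\le R .
\]
\end{lemma}

\begin{proof}
Write $\cC=\pi(S_R^+\cap\mathcal L)$, and $X_i=\pi(M_i)$ with
$M_i\in S_R^+\cap\mathcal L$. The range of a feasible matrix of maximal rank
contains the range of every feasible matrix. Restricting to it, we may assume that
$\mathcal L$ contains a positive definite matrix. Strong duality then gives, for
each $y$, a matrix $F\succeq0$ with $\SDP_\cC(y)-\<y,\pi(M)\>=\<F,M\>$ for all
$M\in\mathcal L$. The set of such pairs $(y,F)$ is closed and has convex fibers, so
the element $F(y)$ of least norm is a Borel function of $y$.

Compress all matrices to the sum of the ranges of the $M_i$, and call its dimension
$R'$. Let $\bar M=\sum_j\beta_jM_j$ maximize the determinant over the convex hull
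of the $M_i$. Then $\bar M\succ0$, and first-order optimality gives
$\Tr(\bar M^{-1}M_i)\le R'$. Replace $M_i$ by $\bar M^{-1/2}M_i\bar M^{-1/2}$, and
$F$ by $\bar M^{1/2}F\bar M^{1/2}$.
\end{proof}

\section{Proof of Theorem \ref{thm:approx}}\label{app:approx}

\subsection{Decompositions into squares}

For bounded $F:\Omega\to S_R^+$, define its height, mass and weight by
\[
 h(F)=\sup_z\|F(z)\|_\op,\qquad m(F)=\E_\QQ\Tr F,\qquad
 w(F)=h(F)^{3/4}m(F)^{1/4}.
\]
A \emph{root} is a bounded measurable function $B$ on $\Omega$ whose values are
linear maps from $\R^R$ to some Hilbert space. Then $B^*B:\Omega\to S_R^+$ has mass
$\|B\|_2^2$. For an integer $K\ge1$ and $\eta\in(0,1)$, the \emph{cost} of $B$ is
\[
 w_{K,\eta}(B)=h(B^*B)^{3/4}\big(\|B_{>K}\|_2^2+\eta^4\|B\|_2^2\big)^{1/4}.
\]
The cost does not increase when $K$ increases or $\eta$ decreases. If $B$ is a
root, so is $V_tB$, and Lemma~\ref{lem:dilation}$(a)$ gives
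\begin{equation}\label{eq:V}
 (V_tB)^*(V_tB)=T_t(B^*B),\qquad w_{K,\eta}(V_tB)\le w_{K,\eta}(B).
\end{equation}

We say that $\sS(t,K,\eta,\gamma)$ holds if, for every bounded $F:\Omega\to S_R^+$,
there are finitely many roots $B^{(i)}$ with
\[
 T_tF=\sum_iB^{(i)*}B^{(i)},\qquad \sum_iw_{K,\eta}(B^{(i)})\le\gamma\,w(F).
\]
By \eqref{eq:V}, this property persists when $t$ is increased.

\begin{lemma}\label{lem:base}
$\sS(12/K,\,K,\,1/16,\,1/4)$ holds for every $K\ge1$.
\end{lemma}

\begin{proof}
Put $t=6/K$ and $\eta=1/16$. We may assume that $h=h(F)>0$. Let $G=T_tF$. As in
\eqref{eq:logistic},
\[
 T_tF=B^*B+F^{(1)},\qquad B=G/\sqrt h,\qquad F^{(1)}=G-G^2/h .
\]
We have $0\preceq F^{(1)}\preceq(h/4)I$ and $m(F^{(1)})\le m(F)$, so
$w(F^{(1)})\le4^{-3/4}w(F)$. Also $h(B^*B)\le h$. Since $\|F\|_2^2\le h\,m(F)$, we
have $\|B\|_2^2\le m(F)$ and $\|B_{>K}\|_2^2\le e^{-2tK}m(F)$. Hence
\[
 w_{K,\eta}(B)\le(e^{-12}+2^{-16})^{1/4}w(F)\le0.075\,w(F).
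\]
The same step applied to $F^{(1)}$ gives
$T_tF^{(1)}=\widetilde B^*\widetilde B+F^{(2)}$, with
$w_{K,\eta}(\widetilde B)\le0.027\,w(F)$ and $w(F^{(2)})\le w(F)/8$. The root
$(F^{(2)})^{1/2}$ has cost at most $(1+\eta^4)^{1/4}w(F^{(2)})\le0.126\,w(F)$. The
three roots $V_tB$, $\widetilde B$ and $(F^{(2)})^{1/2}$ decompose $T_{2t}F$, and
their total cost is at most $w(F)/4$.
\end{proof}

\subsection{Squaring the error}

Given a root $B$, a time $s>0$ and a threshold $J\ge0$, define the roots
\[
 B'=\Pi_{\le J}V_sB,\qquad B''=\Pi_{>J}V_sB .
\]
They map into orthogonal subspaces, so that at every point of $\Omega$
\begin{equation}\label{eq:split}
 T_s(B^*B)=B'^*B'+B''^*B'' .
\end{equation}
In particular, both terms have height at most $h(B^*B)$. Let $p=1-e^{-2s}$ and
$K'\ge K$. Lemma~\ref{lem:dilation}$(b)$ gives
\begin{align}
 \|B''\|_2^2&\le\|B_{>K}\|_2^2+\Pr\{\Bin(K,p)>J\}\,\|B\|_2^2,\label{eq:high}\\
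 \|B'_{>K'}\|_2^2&\le\|\Pi_{\le J}V_sB_{>K'}\|_2^2
 \le\Pr\{\Bin(K',p)\le J\}\,\|B_{>K}\|_2^2 .\label{eq:low}
\end{align}
The first inequality in \eqref{eq:low} holds because $\Pi_{\le J}V_s$ does not
increase degree.

\begin{lemma}\label{lem:double}
Assume $\sS(t,K,\eta,\gamma)$ with $\eta\le\gamma$. Suppose that $s$, $J$ and
$K'\ge K$ make both binomial probabilities in \eqref{eq:high} and \eqref{eq:low} at
most $\eta^4$. Then $\sS(2t+s,K',\eta^2,2\gamma^2)$ holds.
\end{lemma}

\begin{proof}
Decompose $T_tF$ by the hypothesis, and apply \eqref{eq:split} to each resulting
root $B$. By \eqref{eq:high}, \eqref{eq:low} and $\|B'\|_2\le\|B\|_2$,
\[
 w_{K',\eta^2}(B')\le\eta\,w_{K,\eta}(B),\qquad w(B''^*B'')\le w_{K,\eta}(B).
\]
Now apply $T_t$ once more. For $B'^*B'$ use the root $V_tB'$, and for $B''^*B''$
use the hypothesis again. This decomposes $T_{t+s}(B^*B)$ into roots whose total
$(K',\eta^2)$-cost is at most $(\eta+\gamma)w_{K,\eta}(B)$. Summing over $B$ gives
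a total cost of at most $(\eta+\gamma)\gamma\,w(F)\le2\gamma^2w(F)$.
\end{proof}

We iterate Lemma~\ref{lem:double}, relaxing the degree threshold slightly at each
level. A similar schedule is used for finding a biased coin in \cite{GM,GS}.

\begin{lemma}\label{lem:iterate}
Let $\eps\in(0,1]$ and let $K$ be large enough in terms of $\eps$. Then
$\sS(\eps/2,K,\eta,\gamma)$ holds for some $\eta\ge2^{-K}$ and
$\gamma\le\exp(-c\eps K/\log^3K)$, where $c$ is an absolute constant.
\end{lemma}

\begin{proof}
Let $\ell\ge1$ be the largest integer with $2000\cdot2^\ell\ell^3\le\eps K/2$. Then
$2^\ell\ge c\eps K/\log^3K$. Put $b=\lfloor K/(2\ell)\rfloor\ge K/(4\ell)$, and for
$0\le i\le\ell$ let
\[
 K_i=K-(\ell-i)b\in[K/2,K],\qquad \eta_i=2^{-4\cdot2^i},\qquad
 \gamma_i=\tfrac12\,2^{-2^i}.
\]
Thus $\eta_{i+1}=\eta_i^2$, $\gamma_{i+1}=2\gamma_i^2$ and $\eta_i\le\gamma_i$. For
$i<\ell$, set
\[
 p_i=\frac{200\cdot2^iK}{b^2}\le\frac{3200\cdot2^i\ell^2}{K}\le\frac12,\qquad
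 J_i=p_i(K_i+b/2),
\]
and define $s_i$ by $1-e^{-2s_i}=p_i$, so that $s_i\le p_i$. By Chernoff's bounds,
both $\Pr\{\Bin(K_i,p_i)>J_i\}$ and $\Pr\{\Bin(K_{i+1},p_i)\le J_i\}$ are at most
$\exp(-p_ib^2/(12K))\le\eta_i^4$.

Lemmas~\ref{lem:base} and~\ref{lem:double} now give $\sS(t_i,K_i,\eta_i,\gamma_i)$
for all $i\le\ell$, where $t_0\le24/K$ and $t_{i+1}=2t_i+s_i$. Finally,
\[
 t_\ell\le\frac{24\cdot2^\ell}K+\sum_{i<\ell}2^{\ell-1-i}p_i
 \le\frac{2^\ell(24+1600\ell^3)}K\le\frac\eps2,
\]
and $\eta_\ell\ge2^{-K}$ because $4\cdot2^\ell\le K$.
\end{proof}

\subsection{Passing to polynomials}

Let $s=\eps/2$. Take $\kappa$ from Lemma~\ref{lem:dilation}$(c)$ at time $s$, and
$\vartheta$ from Lemma~\ref{lem:analytic}. Choose an integer $C_1=C_1(\eps)$ such
that $\vartheta^{C_1K}/(1-\vartheta)\le4^{-K}$ for all $K\ge1$, and put
$K=\lfloor D/(2C_1)\rfloor$. We may assume that Lemma~\ref{lem:iterate} applies to
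$K$, since for bounded $D$ we can take $\widehat F=0$ and enlarge $C$. Let
$\eta,\gamma$ be given by that lemma.

\paragraph{A single root.}
Let $B$ be a root and $h=h(B^*B)$. Apply \eqref{eq:split} with $J=K$. The
probability in \eqref{eq:high} is then zero. Since $\|M\|^4\le Rh^3\Tr M$ whenever
$0\preceq M\preceq hI$, we obtain
\begin{equation}\label{eq:rem}
 \|B''^*B''\|_4\le\big(Rh^3\|B_{>K}\|_2^2\big)^{1/4}\le R^{1/4}w_{K,\eta}(B).
\end{equation}
By Lemma~\ref{lem:dilation}$(c)$,
\[
 B'=\big(2^{\sL'}\Pi_{\le K}\widetilde V\big)\,\kappa^\sL B .
\]
The operator in parentheses has norm at most $2^K$ on $L^8$ and does not increase
degree. Apply it to the polynomial of degree at most $C_1K$ that approximates
$\kappa^\sL B$ in Lemma~\ref{lem:analytic}. This gives a polynomial $\widehat B$ of
degree at most $C_1K$ with
\[
 \|B'-\widehat B\|_8\le2^{-K}\|B\|_8\le\eta\|B\|_8 .
\]
Moreover $\|B'\|_8\le\|B\|_8$, and
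$\|B\|_8^8=\E(\Tr B^*B)^4\le(Rh)^3\|B\|_2^2$. By H\"older's inequality,
\begin{equation}\label{eq:main-part}
 \|B'^*B'-\widehat B^*\widehat B\|_4\le3\eta\|B\|_8^2\le3R^{3/4}w_{K,\eta}(B).
\end{equation}

\paragraph{Bounded $F$.}
Sum \eqref{eq:rem} and \eqref{eq:main-part} over the roots in the decomposition of
$T_{\eps/2}F$ from Lemma~\ref{lem:iterate}. The polynomial
$\widehat F=\sum\widehat B^*\widehat B$ has degree at most $2C_1K\le D$, is
positive semidefinite everywhere, and satisfies
\begin{equation}\label{eq:bounded}
 \|T_\eps F-\widehat F\|_4\le4R^{3/4}\gamma\,w(F).
\end{equation}

\paragraph{General $F$.}
Normalize $\|F\|_8=1$. Write $F=\sum_{j\ge0}F^{[j]}$, where $F^{[0]}$ is the
restriction of $F$ to $\{\|F\|\le1\}$, and $F^{[j]}$ is its restriction to
$\{2^{j-1}<\|F\|\le2^j\}$ for $j\ge1$. Markov's inequality gives
$m(F^{[j]})\le\sqrt R\,2^j2^{-8(j-1)}$, and therefore
$w(F^{[j]})\le4R^{1/8}2^{-j}$.

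Apply \eqref{eq:bounded} to each $F^{[j]}$. The series of the resulting polynomials
converges in $L^4$. It also converges pointwise, because polynomials of degree at
most $D$ form a finite-dimensional space. Its sum $\widehat F$ is thus positive
semidefinite everywhere, and $\|T_\eps F-\widehat F\|_4\le32R\gamma$. The bound on
$\gamma$ completes the proof. \qed

\section{Proof of Theorem \ref{thm:transfer}}\label{app:transfer}

Fix $X_1,\dots,X_\ell\in\cC$ and apply Lemma~\ref{lem:factor}. Write $F(z)$ for
$F(y(z))$, and put $\bar X=\sum_i\beta_iX_i\in\cC$. Then
\begin{equation}\label{eq:two}
 \Tr F=v-\<y,\bar X\>,\qquad \<F,M_i-I\>=\<y,\bar X-X_i\> .
\end{equation}
The first identity shows that $\|F\|_8\le\diam(\cC)\|y\|_8$. Let $\widehat F$ be
given by Theorem~\ref{thm:approx}, and set $\Xi=\widehat F-T_\eps F$, so that
\begin{equation}\label{eq:Xi}
 \|\Xi\|_4\le CR\,e^{-cD/\log^3D}\diam(\cC)\|y\|_8 .
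\end{equation}

The error $\Xi$ is small under $\QQ$, but it is not a polynomial, so $\chi$ does
not control it under $\PP$. However, we only need one of its components. Let
$\Xi_0(z)$ be the orthogonal projection of $\Xi(z)$ onto the span of the matrices
$M_i-I$. By the second identity in \eqref{eq:two}, each $\<T_\eps F,M_i-I\>$ is a
polynomial of degree at most $D$. Hence so is $\Xi_0$.

Define the polynomial $\hat v=\Tr\widehat F+\<T_\eps y,\bar X\>$. By
\eqref{eq:two}, $\hat v=T_\eps v+\Tr\Xi$, and
\[
 0\le\<\widehat F,M_i\>
 =\Tr\widehat F+\<T_\eps F,M_i-I\>+\<\Xi_0,M_i-I\>
 =\hat v-\<T_\eps y,X_i\>+\<\Xi_0,M_i-I\> .
\]
This is a relation between polynomials, so it holds at every point of $\Omega$.
Since $\|M_i-I\|\le2R$, we conclude that everywhere
\begin{equation}\label{eq:pointwise}
 \max_i\<T_\eps y,X_i\>\le\hat v+2R\,\|\Xi_0\| .
\end{equation}

We now take expectations under $\PP$. Every polynomial $f$ of degree at most $2D$
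satisfies $\E_\PP f\le\E_\QQ f+\chi\sqrt{\Var_\QQ f}\le(1+\chi)\|f\|_2$. As
$T_\eps$ preserves the mean and contracts the variance, this gives
\begin{align*}
 \E_\PP\hat v&\le\E_\QQ v+\chi\sqrt{\Var_\QQ(v)}+(1+\chi)\sqrt R\,\|\Xi\|_2,\\
 \E_\PP\|\Xi_0\|&\le\big(\E_\PP\|\Xi_0\|^2\big)^{1/2}\le(1+\chi)^{1/2}\|\Xi\|_4 .
\end{align*}
Together with \eqref{eq:Xi} and \eqref{eq:pointwise}, these inequalities bound
$\E_\PP\max_i\<T_\eps y,X_i\>$ by the right side of \eqref{eq:transfer}. The bound
does not depend on the points $X_i$. Let them run through a countable dense subset
of $\cC$ and apply monotone convergence. \qed

\section{Proofs for low-rank matrix estimation}\label{app:lowrank}

We use the following standard fact \cite{DS}: for $m\le n$, the singular values of
an $n\times m$ standard Gaussian matrix lie within $O_P(1)$ of the interval
$[\sqrt n-\sqrt m,\sqrt n+\sqrt m]$, with sub-Gaussian tails.

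\subsection{A planted distribution}

Fix $\alpha\in(0,1)$ and put $m=n-\lceil\alpha n\rceil$. Let $\QQ$ be the law of a
standard Gaussian matrix $G\in\R^{n\times m}$. Choose $\beta\in(0,1)$ with
$(1-\beta)^4>1-\alpha$. Draw $\Lambda$ conditioned on the event
$\Lambda^\sT\Lambda\succeq(1-\beta)nI_r$, whose probability tends to one. Let $\PP$
be the law of $(I-\sP_\Lambda)G$, with $G\sim\QQ$ independent of $\Lambda$. The
next lemma is a version of the computations in \cite{BKW,BBKMW}.

\begin{lemma}\label{lem:lowdeg}
There is $c_1=c_1(\alpha,\mu_\Lambda)>0$ such that $\chi_K(\PP)=O(1)$ for
$K\le c_1n$.
\end{lemma}

\begin{proof}
Let $\Lambda'$ be an independent copy of $\Lambda$, and let $(H_\nu)$ be the
orthonormal Hermite polynomials. Write $a_\nu(\Lambda)=\E_\PP[H_\nu\mid\Lambda]$.
Then
\[
 1+\chi_K^2=\E\sum_{|\nu|\le K}a_\nu(\Lambda)a_\nu(\Lambda').
\]
For $\zeta\in(0,1)$, the sum $\sum_\nu\zeta^{|\nu|}a_\nu(\Lambda)a_\nu(\Lambda')$
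is the inner product in $L^2(\QQ)$ of the densities of
$\mathsf N(0,I-\zeta\sP_\Lambda)^{\otimes m}$ and
$\mathsf N(0,I-\zeta\sP_{\Lambda'})^{\otimes m}$. A Gaussian integral evaluates it
as
\[
 \det(I-\zeta^2\sP_\Lambda\sP_{\Lambda'})^{-m/2}
 =\exp\Big(\frac m2\sum_{j\ge1}\frac{\zeta^{2j}}j
 \Tr\big[(\sP_\Lambda\sP_{\Lambda'})^j\big]\Big).
\]
Put $u=\<\sP_\Lambda,\sP_{\Lambda'}\>\in[0,r]$. The traces lie in $[0,u^j]$, so
this series is dominated coefficientwise by $(1-\zeta^2u)^{-m/2}$. Hence
$1+\chi_K^2\le\E\,\Gamma(u)$, where $\Gamma(u)$ is the sum of the coefficients of
$\zeta^0,\dots,\zeta^K$ in $(1-\zeta^2u)^{-m/2}$.

Before conditioning, $\Lambda^\sT\Lambda'$ is a sum of $n$ i.i.d.\ centered
sub-exponential vectors in $\R^{r\times r}$ with identity covariance. Chernoff's
bound, applied in each direction of a fixed fine net of the unit sphere, gives
$\Pr\{\|\Lambda^\sT\Lambda'\|\ge nx\}\le Ce^{-(1-\beta)nx^2/2}$ for all $x$ below a
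small constant. Under the conditioning,
$u\le\|\Lambda^\sT\Lambda'\|^2/((1-\beta)n)^2$. Thus, for some $u_0\in(0,\beta]$,
\begin{equation}\label{eq:tail}
 \Pr\{u\ge x\}\le Ce^{-(1-\beta)^3nx/2},\qquad 0\le x\le u_0 .
\end{equation}

For $u\le u_0$ we have
\[
 \Gamma(u)\le(1-u)^{-m/2}\le\exp\Big(\frac{1-\alpha}{1-\beta}\cdot\frac{nu}2\Big).
\]
By \eqref{eq:tail} and the choice of $\beta$, this range contributes $O(1)$ to
$\E\,\Gamma(u)$. The event $u>u_0$ has probability at most $Ce^{-c_0n}$ for some
$c_0>0$. On it we use $\Gamma(u)\le\zeta^{-K}(1-\zeta^2r)^{-n/2}$, valid for
$0<\zeta<r^{-1/2}$. Choosing first $\zeta$ and then $c_1$ small makes this at most
$e^{c_0n}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:subspace}}

We apply Theorem~\ref{thm:transfer} with $y(G)=-GG^\sT/n$ and
$D=\lfloor c_1n/2\rfloor$. Here $\diam(\cC)\le2\sqrt r$ and $\|y\|_8=O(\sqrt n)$.
By Lemma~\ref{lem:lowdeg} and the bound on $R_n$, the last term of
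\eqref{eq:transfer} tends to zero for each fixed $\eps$.

The function $v(G)=-\inf_{X\in\cC}\<GG^\sT,X\>/n$ is locally Lipschitz, with
$\|\nabla v\|\le2\sqrt r\,\|G\|_\op/n$ almost everywhere. The Gaussian Poincar\'e
inequality gives $\Var_\QQ(v)=O(1/n)$, so the middle term of \eqref{eq:transfer}
also tends to zero.

Next, $T_\eps y=e^{-2\eps}y-(1-e^{-2\eps})(m/n)I$. Under $\PP$ we have
$GG^\sT\preceq\|G\|_\op^2(I-\sP_\Lambda)$. Moreover, every $X\in\cC$ satisfies
$\<I-\sP_\Lambda,X\>=\<\sP_\Lambda,\sP_\Lambda-X\>\le\sqrt r\,\|\sP_\Lambda-X\|$.
Therefore
\[
 \E_\PP\SDP_\cC(T_\eps y)\ge-2\eps r
 -\frac{\sqrt r}n\,\E\big[\|G\|_\op^2\dist(\sP_\Lambda,\cC)\big]
 =-2\eps r-o(1),
\]
because the distance is bounded and tends to zero in probability. Hence
$\E_\QQ v\ge-2\eps r-o(1)$ for every $\eps\in(0,1]$. Since $v\le0$, it follows that
$v\toP0$ under $\QQ$.

Under $\QQ$, the subspace $E=\ker G^\sT$ is uniform of dimension
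$\lceil\alpha n\rceil$. With probability tending to one,
$GG^\sT/n\succeq\frac12(1-\sqrt{1-\alpha})^2(I-\sP_E)$, and the proposition
follows. \qed

\subsection{Proof of Theorem \ref{thm:main}}

\paragraph{Lower bound on the value.}
Let $\sP^\perp$ be a projector of rank $d-r$ in $\R^d$, depending only on $\Theta$,
with $\sP^\perp\Theta=0$. Then $AA^\sT\succeq A\sP^\perp A^\sT=Z\sP^\perp Z^\sT$,
so
\[
 Y\succeq Y_0:=(Z\sP^\perp Z^\sT-dI)/\sqrt{nd}.
\]
The matrix $Y_0$ is orthogonally invariant, and $\|Y_0\|_\op=O_P(1)$. Its empirical
spectral distribution converges to a law whose support has right endpoint
$\lambda_+$. This is a rescaled Marchenko--Pastur law if $\delta<\infty$, and the
semicircle law if $\delta=\infty$ \cite{BY}.

Fix $\xi>0$. For small enough $\alpha<\min(1,\delta)$, the $\lceil\alpha n\rceil$
largest eigenvalues of $Y_0$ exceed $\lambda_+-\xi$ with probability tending to
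one. Their eigenvectors span a uniformly random subspace $E$. On this event, all
$X\in\cC$ satisfy
\[
 \<Y,X\>\ge\<Y_0,X\>\ge r(\lambda_+-\xi)-2\|Y_0\|_\op\<I-\sP_E,X\> .
\]
As $\xi$ is arbitrary, Proposition~\ref{prop:subspace} gives
\begin{equation}\label{eq:lower}
 \SDP_\cC(Y)\ge r\lambda_+-o_P(1).
\end{equation}

\paragraph{Correlated solutions have a smaller value.}
Condition on $\Lambda,\Theta$ and let $S=s_n\Lambda\Theta^\sT$. By the law of large
numbers and $q\le1$, we have $\|S\|_\op^2\le(1+o_P(1))\sqrt{nd}$. For $a\in[0,1]$,
let $U_a$ be the set of unit vectors $x\in\R^n$ with $\|\sP_\Lambda x\|\ge a$.

Let $g\in\R^n$ and $g'\in\R^d$ be independent standard Gaussian vectors. On pairs
of unit vectors, the process $x^\sT Zx'$ has increments of no larger variance than
those of $\<g,x\>+\<g',x'\>$. The Sudakov--Fernique inequality for processes with
equal means \cite[Theorem 2.2.3]{AT} therefore gives
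\[
 \E_Z\max_{x\in U_a}\|A^\sT x\|
 \le\E_{g,g'}\max_{x\in U_a}\big\{\|S^\sT x+g'\|+\<g,x\>\big\}.
\]
Write $b=\|\sP_\Lambda x\|$. The vector $S^\sT x$ lies in the span of $\Theta$ and
has norm at most $b\|S\|_\op$. Hence the expression in braces is at most
\[
 \sqrt{d+b^2\|S\|_\op^2}+\sqrt{n(1-b^2)}
 +\|\sP_\Theta g'\|+\|\sP_\Lambda g\|
 +\big|\|g'\|-\sqrt d\big|+\big|\|g\|-\sqrt n\big| .
\]
The last four terms do not depend on $x$ and have bounded expectation. Since
$\sqrt{1-b^2}\le1-b^2/2-b^4/8$, the sum of the first two is at most
$\sqrt d+\sqrt n\,(1-b^4/8+o_P(1))$. By Gaussian concentration,
\[
 \max_{x\in U_a}\|A^\sT x\|\le\sqrt d+\sqrt n\,(1-a^4/8+o_P(1)).
\]
Squaring gives $\max_{x\in U_a}x^\sT Yx\le\lambda_+-a^4/4+o_P(1)$. Applying this on
arbitrarily fine finite grids of values of $a$, we find that
$x^\sT Yx\le\lambda_+-\|\sP_\Lambda x\|^4/4+o_P(1)$ uniformly over unit vectors
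$x$. Now expand $X\in\cF_{n,r}$ in its eigenvectors and use the Cauchy--Schwarz
inequality. Uniformly over $\cF_{n,r}$,
\begin{equation}\label{eq:upper}
 \<Y,X\>\le r\lambda_+-\frac{\<X,\sP_\Lambda\>^2}{4r}+o_P(1).
\end{equation}
Claims $(a)$ and $(b)$ follow from \eqref{eq:lower} and \eqref{eq:upper}. \qed

\subsection{Proof of Corollary \ref{cor:sk}}

The set $\cC\cap\cF_{n,1}$ satisfies Assumption~\ref{ass} with $\mu_\Lambda$ uniform
on $\{\pm1\}$. The matrix $W$ is orthogonally invariant, has norm $O_P(1)$, and
obeys the semicircle law on $[-2,2]$. The proof of \eqref{eq:lower} therefore
applies with $W$ in place of $Y_0$. By Example~\ref{ex:sos}, SoS of degree at most
$n/\log^4n$ has $\log R=O(n\log\log n/\log^4n)$. \qed

\section{Proofs for the clustering and 3XOR examples}\label{app:examples}

\subsection{Proof of Corollary \ref{cor:gmm}}

Let the columns of $O\in\R^{k\times(k-1)}$ form an orthonormal basis of
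$\one_k^\perp$. Put $\widetilde\Lambda=\sqrt k\,\Lambda O$ and
$\widetilde\Theta=\Theta O/\sqrt k$. The rows of $\widetilde\Lambda$ are bounded and
centered, with covariance $I_{k-1}$. Those of $\widetilde\Theta$ have covariance
$(q_\Theta/k)I_{k-1}$. Moreover,
\[
 \Lambda\Theta^\sT=\widetilde\Lambda\widetilde\Theta^\sT+\one_n(\Theta\one_k/k)^\sT .
\]
Let $\widetilde Y$ be defined as $Y$, but from
$s_n\widetilde\Lambda\widetilde\Theta^\sT+Z$.

The set $\widetilde\cC=\cC-\sP_{\one}$ lies in $\cF_{n,k-1}$, and its elements
annihilate $\one_n$. Hence $\<Y,X\>=\<Y,\sP_\one\>+\<\widetilde Y,X-\sP_\one\>$ for
all $X\in\cC$. The empirical mean of the rows of $\widetilde\Lambda$ tends to zero,
so $\|\sP_\Lambda-\sP_\one-\sP_{\widetilde\Lambda}\|\toP0$. Changing $O_P(\sqrt n)$
labels makes the true partition balanced, so $\dist(\sP_\Lambda,\cC)\toP0$.

Thus $\widetilde\cC$ satisfies Assumption~\ref{ass} with $r=k-1$, and
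$q=q_\Theta/k\le1$. Theorem~\ref{thm:main}$(b)$ gives
\[
 \<\widehat X,\sP_\Lambda\>-1
 =\<\widehat X-\sP_\one,\sP_{\widetilde\Lambda}\>+o_P(1)\toP0,
\]
as claimed. \qed

\subsection{Proof of Corollary \ref{cor:xor}}

Put $p=m/N$. Under $\PP$, draw $x$ uniformly from $\{\pm1\}^n$, and independently
set $z_e=x_e$ with probability $p$ and $z_e=0$ otherwise. The functions $1$,
$z_e/\sqrt p$ and $(z_e^2-p)/\sqrt{p(1-p)}$ form an orthonormal basis for
coordinate $e$ under $\QQ$. Given $x$, their means under $\PP$ are $1$,
$\sqrt p\,x_e$ and $0$. Hence
\[
 \chi_K^2=\sum_{j=1}^Kp^j\,\#\Big\{\text{sets $\mathcal E$ of $j$ triples}:
 \prod_{e\in\mathcal E}x_e\equiv1\Big\}
 \le\sum_{j=1}^K\frac{p^j}{j!}\,\E\Big(\sum_ix_i\Big)^{3j}
 \le\sum_{j=1}^K\big(C\Delta\sqrt{j/n}\big)^j .
\]
The last step uses $\E(\sum_ix_i)^{3j}\le(3jn)^{3j/2}$, $j!\ge(j/e)^j$ and
$p\le C\Delta/n^2$. For $D=\lfloor cn/\Delta^2\rfloor$ with $c$ small, this gives
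$\chi_{2D}^2=O(\Delta/\sqrt n)=o(1)$.

Apply Theorem~\ref{thm:transfer} with $y=z/m$, so that $T_\eps y=e^{-\eps}y$. Since
$\cC$ contains the planted solution, the left side of \eqref{eq:transfer} is at
least $e^{-\eps}$. We have $|v|\le\sum_e|z_e|/m$, and this upper bound converges to
$1$ in $L^2(\QQ)$. In particular, $\Var_\QQ(v)=O(1)$. The last term of
\eqref{eq:transfer} tends to zero, because $\diam(\cC)\|y\|_8$ is polynomial in
$n$, $D=\Omega(n^{2a})$ and $\log R=o(D/\log^3D)$.

As $\eps$ is arbitrary, $\E_\QQ v\ge1-o(1)$. Together with the upper bound on $v$,
this gives $v\toP1$. \qed

\end{document}
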